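\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\err}{\mathcal{O}(L^{-\infty})}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\done}{\hfill$\square$}

\begin{document}
\title{A rational many-body index from the spectral gap alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a spectral gap suffices to quantize charge transport in two dimensions. For every gapped ground state of a finite-range, charge-conserving Hamiltonian of spins or fermions on $\bbZ^2$, there is an integer $p$ such that every pump along a fixed line transports a multiple of $1/p$. The denominator is bounded in terms of the gap, the interaction range and the on-site dimension. Nothing is assumed about degeneracy on a torus, topological order or anyons. In particular, the Hall conductance is always rational. The proof rests on an entropy bound that holds uniformly at all scales.
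\end{abstract}
\maketitle

\head{Introduction.}
Quantized charge transport is the most direct signature of topology in an insulator, and deriving it from a microscopic Hamiltonian is an old problem. For interacting particles on a torus, Hastings and Michalakis proved that a unique gapped ground state has integer Hall conductance \cite{HM}. Bachmann, Bols, De Roeck and Fraas attached an index to any local charge-conserving process that preserves the ground states. They showed that it is a multiple of $1/p$ if there are $p$ locally indistinguishable ground states \cite{BBDF,BBDF2}.

The infinite plane has no such degeneracy to supply the denominator, and the results known to us all assume a substitute. The conductance is an integer for invertible states \cite{KS,BST}. It is rational under approximate Haag duality with finitely many superselection sectors \cite{BCFO}, or if the state has finite anyonic type \cite{Drouot}. In this letter we remove these assumptions, and we bound the denominator by the local parameters of the Hamiltonian.

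Our entropy estimates owe much to OpenAI's area law \cite{OA1} and its companion \cite{OA2}. Those theorems require a unique gapped ground state of spins in a finite planar domain, which a Hall system with its edge modes is not expected to have. We therefore prove all the estimates we need in the Supplementary Material (SM), where we also say which ideas are borrowed.

\head{Gapped systems and pumps.}
Each site of $\bbZ^2$ carries a spin or finitely many fermionic modes, with Hilbert space dimension $d$. For fermions, all states, charges and interaction terms are even. The Hamiltonian is $H=\sum_xh_x$, where $h_x$ is supported within distance $R\in\mathbb N$ of $x$ and $\|h_x\|\le1$. We fix a state $\omega$ such that, for some $\gamma>0$ and all finitely supported $O$,
\begin{equation}\label{gap}
\omega(O^\dagger[H,O])\ge\gamma\big(\omega(O^\dagger O)-|\omega(O)|^2\big).
\end{equation}
Such a state is pure. In its GNS representation, $H\Omega=0$ and $H\ge\gamma(1-|\Omega\rangle\langle\Omega|)$. Constants $c,C>0$ depend only on $d,R,\gamma$.

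The charge in a set $A$ is $Q_A=\sum_{x\in A}q_x$. The on-site operators $q_x$ are uniformly bounded and have integer spectrum, and every $h_x$ conserves the total charge. An observable is \emph{almost local} at $x$ if it can be approximated, up to $\mathcal O(r^{-\infty})$, within distance $r$ of $x$.

Let $G(s)=\sum_{n\in\bbZ}g_n(s)$, $0\le s\le1$, be piecewise continuous. Its terms are self-adjoint, conserve charge and are uniformly almost local at $(n,0)$. It generates automorphisms by $\partial_s\alpha_s(O)=\alpha_s(i[G(s),O])$. We call $\alpha=\alpha_1$ a \emph{pump} if $\omega\circ\alpha=\omega$. Following \cite{BBDF}, its index is the charge carried into the half-plane $\Gamma=\{x_1>0\}$:
\begin{equation}
\Ind(\omega,\alpha)=\omega(T),\qquad T=\int_0^1\alpha_s\big(i[G(s),Q_\Gamma]\big)\,ds .
\end{equation}
The commutator converges in norm by charge conservation.

\head{Index Theorem.}
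\emph{There is a number $p_0=p_0(d,R,\gamma)$ with the following property. For every state satisfying \eqref{gap}, there is a positive integer $p\le p_0$ such that $p\,\Ind(\omega,\alpha)\in\bbZ$ for all pumps $\alpha$.}

\medskip
The same $p$ serves all pumps, whatever their range or strength. Note that the indices form a group. Running two pumps in succession transports $T+\alpha(T')$, and running a pump backwards transports $-\alpha^{-1}(T)$. It is therefore enough to show that the index takes at most $p_0$ values modulo $1$.

\subsection{Proof of the index theorem}

\head{Filtering.}
For each $\beta<1$ there is a real even function $w$ with $\int w=1$, $|w(t)|\le Ce^{-|t|^\beta}$ and $\widehat w$ supported in $(-\gamma,\gamma)$ \cite{BMNS}. Set
\begin{equation}\label{filter}
\overline O=\int w(t)e^{itH}Oe^{-itH}dt,\qquad\text{so that}\qquad\overline O\,\Omega=\omega(O)\Omega .
\end{equation}
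We use Lieb-Robinson bounds \cite{NSY} throughout to localize filtered and evolved observables.

\head{Entropy.}
We write $S$ for the von Neumann entropy, $S(A|B)=S(AB)-S(B)$, and $I$ for the (conditional) mutual information. The central quantity is
$$
\Delta(A|B)=S(A)+S(A|B).
$$
It depends only on the marginal on $AB$, and it decreases when the buffer $B$ grows. In a pure state it equals $I(A:(AB)^c)$. Its vanishing for discs is an axiom of the entanglement bootstrap \cite{SKK}. For disjoint $A,B,E,E'$,
\begin{equation}\label{ssa}
I(A:E|E')\le\Delta(A|B),\qquad I(A:E|BE')\le\Delta(A|B),\qquad I(A:E|E')\le2S(A).
\end{equation}
These follow from $|S(A|\cdot)|\le S(A)$ and the two forms of strong subadditivity, $-S(A|EE')\le S(A|B)$ and $S(A|BE')\le S(A|B)$.

For an $L\times L$ square $X$, let $N(X)$ be the union of the four $L\times L$ squares that share a side with it. We call $X\cup N(X)$ the \emph{cross} of $X$. The next lemma is proved in SM.

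\head{Cross Lemma.}
\emph{In the state $\omega$, $\Delta(X|N(X))\le C$ for all squares $X$ of all sizes.}

\medskip
Tile the plane by a checkerboard of $L\times L$ squares with a vertex at $(\frac12,\frac12)$. Let $\Lambda$ be the $20L\times20L$ square centred there. The \emph{ring} consists of the tiles touching $\partial\Lambda$, together with the black neighbours of the white ones. It has a bounded number of tiles.

\head{Counting Lemma.}
\emph{Let $\omega_1,\dots,\omega_N$ be states that agree with $\omega$, up to $\err$ in norm, on the cross of each tile of the ring. Suppose that a measurement in the ring identifies $\omega_n$ with error probability tending to $0$ as $L\to\infty$. Then $N\le p_0(d,R,\gamma)$.}

\emph{Proof}: Consider $N^{-1}\sum_n|n\rangle\langle n|\otimes\omega_n$. By continuity of entropy, $\Delta(X|N(X))\le C+o(1)$ in this state for every tile of the ring. Expand $I(n:\text{ring})$ by the chain rule, taking the black tiles first. The buffer of a black tile avoids all earlier tiles, so the first bound in \eqref{ssa} applies. The buffer of a white tile consists of earlier tiles, so the second bound applies. Hence $I(n:\text{ring})\le C$ for large $L$. The measurement gives $I(n:\text{ring})\ge\log N-o(1)$. \done

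This use of two colours goes back to Bravyi, Poulin and Terhal \cite{BPT}; see also \cite{OA1,OA2}.

\head{Core argument.}
Fix a pump and write $G=G_-+G_+$, where $G_-$ contains the terms with $n\le0$. Let $\alpha^-$ be generated by $G_-$, and put $\omega'=\omega\circ\alpha^-$. In this paragraph, $\simeq$ means equality up to $\err$, with constants that may depend on the pump and on the charge.

Each cross of the ring lies at distance at least $L$ from one of the two horizontal half-axes. On that cross, $\alpha^-\simeq\mathrm{id}$ or $\alpha^-\simeq\alpha$. In both cases $\omega'\simeq\omega$ there.

We now show that the ring nevertheless detects the index. Let
$$
\widehat Q=\overline{Q_\Lambda}-\omega(Q_\Lambda)=Q_\Lambda-K-\omega(Q_\Lambda).
$$
Then $\widehat Q\Omega=0$. Since $[H,Q_\Lambda]$ is supported along $\partial\Lambda$, the operator $K$ is a sum of $\mathcal O(L)$ uniformly almost local terms along $\partial\Lambda$. The charge in the interior of $\Lambda$ has integer spectrum. Thus, as in \cite{BBDF}, $e^{2\pi i\widehat Q}\simeq W$ for a unitary $W$ supported in the ring.

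By charge conservation, the operators
$$
D_\pm=\int_0^1\alpha_s\big(i[G_\pm(s),\widehat Q]\big)ds
$$
are, up to $\err$, uniformly almost local at $(\pm10L,0)$. Moreover,
$$
\alpha(\widehat Q)=\widehat Q+D_-+D_+,\qquad\alpha^-(\widehat Q)\simeq\widehat Q+D_- .
$$
Invariance of $\omega$ gives $\alpha(\widehat Q)\Omega=0$, hence $D_-\Omega=-D_+\Omega$. By exponential clustering \cite{clustering},
$$
\omega(D_-^2)=-\omega(D_-D_+)\simeq-\omega(D_-)\omega(D_+)=\omega(D_-)^2 .
$$
So $\alpha^-(\widehat Q)\Omega\simeq\omega(D_-)\Omega$.

It remains to identify $\omega(D_-)$. The contribution of $K$ to $D_-$ is $\simeq K_--\alpha(K_-)$, where $K_-$ is the left half of $K$. This has zero expectation. The contribution of $Q_\Lambda$ is $\simeq$ the charge transported across the vertical line through the left side of $\Lambda$. It differs from $T$ by the limit of $\alpha(Q_B)-Q_B$ over tall boxes $B$ between the two vertical lines, and this too has zero expectation. Therefore
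$$
\omega'(W)\simeq e^{2\pi i\,\Ind(\omega,\alpha)} .
$$
If $N$ pumps have distinct indices modulo $1$, measuring $W$ tells their states $\omega'$ apart. The Counting Lemma gives $N\le p_0$. The indices thus form a subgroup of $\mathbb R/\bbZ$ of some order $p\le p_0$. \done

\subsection{Examples}

\head{Hall conductance in the plane.}
Let $Q$ be the charge of the upper half-plane, and let $K=Q-\overline Q$, a sum of almost local terms along the horizontal axis. Threading a unit of flux is the flow of $Q-K$ for a time $2\pi$. It preserves $\omega$ by \eqref{filter}. Since $e^{2\pi iQ}$ acts trivially, it is the pump with $G(s)=-2\pi e^{2\pi isQ}Ke^{-2\pi isQ}$. Up to orientation, its index is the Hall conductance $\sigma$ in units of $e^2/h$ \cite{KS,BCFO,Drouot}. Hence, for every gapped ground state,
$$
\sigma=\frac qp\,\frac{e^2}{h},\qquad q\in\bbZ,\quad1\le p\le p_0(d,R,\gamma).
$$

\head{Hall conductance on the torus.}
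Consider growing tori with fixed $d,R,\gamma$, whose ground states become indistinguishable by any fixed local observable. Their number may diverge. Every subsequence has a further subsequence along which the local terms and the ground states converge. The limit satisfies \eqref{gap}, and the charge transported by flux threading converges by locality. Thus the Hall conductance approaches the set of fractions with denominator at most $p_0$, however large the degeneracy is.

\subsection{Conclusions}
In two dimensions, the gap limits the information that a ring can hold about the excitation it surrounds. Fractional charge is such information, so the index is rational with a bounded denominator. Our $p_0$ is enormous, and we have not tried to optimize it. Lattice translations, which \cite{BBDF} treat on the torus, are not pumps along a line, and we do not prove that the filling factor in the plane is rational. Nor do we prove the anyon hypotheses of \cite{BCFO,Drouot}; the argument bypasses them.

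\clearpage
\section{Supplementary Material}

We prove the Cross Lemma in three stages. First we push the entropy below the volume. Next we bound the information that crosses a thin collar. Finally we shrink the collar to a point at the corners of a square.

The first stage is a variant of the optimized-filter argument of \cite{OA1}. The positive Hamiltonian, the auxiliary entangled pair and the use of Young diagrams in the second stage also come from \cite{OA1}. The Brickwork Lemma is new, and replaces the interpolation of operator metrics used there. In the third stage we alternate between enlarging regions and amplifying with the gap, as in \cite{OA2}. That work stops at a separation of order $\log L$, whereas we reach a bounded one.

\head{Conventions.}
Unless indicated otherwise, entropies and marginals $\rho_A$ refer to $\omega$. All errors $\err$ and all thresholds of largeness now depend only on $d,R,\gamma$. A finite set and its complement define a tensor factorization of the GNS space, so cofinite sets also have entropies. If two states are at trace distance $\epsilon$, their values of $S(A|B)$ differ by at most
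\begin{equation}\label{cont}
C\epsilon\log\dim A+C\sqrt\epsilon ,
\end{equation}
whatever the size of $B$ \cite{Winter}.

A finite set $X$ is \emph{convex} if it consists of all sites in its convex hull. Then $X^t$ denotes the set of sites within distance $t$ of the hull. Let $s(L)$ be the supremum of $S(X)$ over convex sets of diameter at most $L$.

For fermions, an ordered list of disjoint regions defines a Jordan-Wigner factorization. An even operator supported in a run of consecutive regions acts only on their factors. In an even state, the entropy of such a run is the entropy of those factors. Suitable orders give both forms of strong subadditivity. Nested regions are always ordered from the inside out. The two further points where fermions matter are noted below.

\section{Entropy below the volume}

A term $h$ of $H$ is \emph{cut} by $A$ if its support meets both $A$ and $A^c$. It is then a sum of boundedly many products of bounded operators on the two sides. For any Schmidt decomposition $\sum_i\sqrt{\lambda_i}|ii\rangle$ across this cut, Cauchy-Schwarz gives
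\begin{equation}\label{row}
\sum_j|h_{ij}|\le C,\qquad h_{ij}=\langle ii|h|jj\rangle .
\end{equation}

\head{Tail Lemma} (cf.\ \cite{AHS,OA1}).
\emph{Suppose that the finite set $A$ cuts at most $b\ge1$ terms. The eigenvalues $\lambda$ of $\rho_A$ with $|\log\lambda+S(A)|\ge t$ have total weight at most $Ce^{-ct/\sqrt b}$.}

\emph{Proof}: Let $f=\rho_A^{-u}$ on the support of $\rho_A$, with $|u|\le1/8$. Only cut terms contribute to $\omega([f,[H,f]])$. So \eqref{gap} gives
$$
\gamma\big(\omega(f^2)-\omega(f)^2\big)\le\sum_{h\text{ cut}}\sum_{i,j}\sqrt{\lambda_i\lambda_j}\,(f_i-f_j)^2|h_{ij}|\le Cbu^2\omega(f^2).
$$
Here we used \eqref{row} and $\sqrt{\lambda_i\lambda_j}(f_i-f_j)^2\le Cu^2(\lambda_if_i^2+\lambda_jf_j^2)$. The latter is the inequality $\sinh^2(ux)\le Cu^2\cosh((1-2u)x)$.

For $|u|\le c/\sqrt b$, the function $g(u)=\log\tr\rho_A^{1-u}-uS(A)$ therefore satisfies $g(2u)\le2g(u)+Cbu^2$. Since $g(0)=g'(0)=0$, iteration gives $g(u)\le Cbu^2$. Markov's inequality concludes the proof. \done

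\head{Subvolume Lemma.}
\emph{There is $\eta\in(0,1/8)$ such that $s(L)\le CL^{2-\eta}$.}

\emph{Proof}: Let $X$ be a square of large side $r$. Let $X_j$ be the concentric square enlarged by $j(2R+1)$ in each direction, for $1\le j\le n=\kappa r$. The integer $\kappa$ is fixed below. Each term of $H$ is cut by at most one $X_j$, and $X_j$ cuts at most $C(r+j)$ terms. Choose weights $a_j\propto(r+j)^{-1}$ with $\sum_ja_j=2$. Then $a_j\le1$ and $\sum_ja_j^2(r+j)\le C/\log\kappa$.

Put $D_j=\exp(S(X_j)-r^{7/4})$. Let $\mathcal N$ be the maximum of $\|F_n\cdots F_1\Omega\|$ over
$$
F_j=y_j^{a_j/2},\qquad y_j\text{ acting on }X_j,\quad y_j\ge1,\quad\tr(y_j-1)\le D_j .
$$
Fix a maximizer, and write $F=F_n\cdots F_1$ and $\phi=F\Omega/\mathcal N$. Let $\phi_j$ be the marginal of $\phi$ on $X_j$.

\emph{Stationarity.} We claim, by downward induction, that $F_j$ commutes with $\phi_j$. If this holds for all larger indices, cyclicity of the trace shows that
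\begin{equation}\label{conj}
\langle\phi|F_n\cdots F_{j+1}\,O\,F_{j+1}^{-1}\cdots F_n^{-1}|\phi\rangle=\langle\phi|O|\phi\rangle\qquad\text{for $O$ supported in }X_{j+1}.
\end{equation}
Hence the variation of $\log\mathcal N$ with $F_j$ is $\mathrm{Re}\,\tr(\phi_j\,\delta F_j\,F_j^{-1})$. It vanishes under unitary conjugations of $F_j$. This forces $F_j^{-1}\phi_jF_j$ to be self-adjoint, which proves the claim.

Now move weight between the eigenvalues of $y_j$. Optimality requires the ratio of corresponding eigenvalues of $\phi_j$ and $y_j$ to be maximal wherever $y_j>1$. Thus $y_j=\max(1,\phi_j/\mu_j)$ for some $\mu_j>0$. In particular, $\log y_j$ is a $1$-Lipschitz function of $\log\phi_j$.

\emph{Energy.} We have $\langle\phi|H|\phi\rangle=\sum_x\mathrm{Re}\langle\phi|h_x-Fh_xF^{-1}|\phi\rangle$. By \eqref{conj}, terms that are not cut contribute nothing. Let $h$ be cut by $X_j$, and let $\lambda_i$ be the nonzero eigenvalues of $\phi_j$. By \eqref{conj} and \eqref{row}, the contribution of $h$ is at most
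$$
\sum_{i,i'}\sqrt{\lambda_i\lambda_{i'}}\,|h_{ii'}|\Big(\cosh\big(\tfrac{a_j}2\log\tfrac{\lambda_i}{\lambda_{i'}}\big)-1\Big)\le Ca_j^2 .
$$
The energy is therefore at most $C/\log\kappa$. We fix $\kappa$ so large that \eqref{gap} gives $|\langle\Omega|\phi\rangle|\ge1/2$.

\emph{Upper bound on $\mathcal N$.} Split the spectrum of $\rho_{X_j}$ at $\exp(-S(X_j)+r^{7/4}/2)$. Below this value use $(F_j-1)^2\le y_j-1$. Above it use the Tail Lemma and $\|F_j\|\le e^{Cr}$. This gives
$$
\|(F_j-1)\Omega\|^2\le e^{-r^{7/4}/2}+Ce^{Cr-cr^{5/4}} .
$$
By maximality, $\|F_{j-1}\cdots F_1\Omega\|\le\mathcal N$. Telescoping the product yields
$$
\mathcal N/2\le|\langle\Omega|F\Omega\rangle|\le1+\mathcal N\sum_j\|(F_j-1)\Omega\|\le1+\mathcal N/4 .
$$
So $\mathcal N\le4$.

\emph{Lower bound on $\mathcal N$.} For any admissible filters, the norm stays at most $\mathcal N$ if we insert a contraction on $X_j$ after each $F_j$. For unitaries, this follows by conjugating the later filters. Contractions are convex combinations of unitaries.

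Let $B_j=X_j\setminus X$. The Tail Lemma gives projectors $\Pi_j$ on $B_j$ and $\Pi_0$ on $X$, of ranks at most $e^{S(B_j)+r}$ and $e^{S(X)+r}$, with $\|\Pi_0\Pi_n\cdots\Pi_1\Omega\|\ge1/2$. So some rank-one projector $E$ on $X$ satisfies $\|E\Pi_n\cdots\Pi_1\Omega\|^2\ge e^{-S(X)-r}/4$. Take $y_j=1+D_jE\Pi_j/\mathrm{rank}\,\Pi_j$ and insert the contractions $E\Pi_j$. We obtain
$$
\log\mathcal N^2\ge\sum_ja_j\big(S(X|B_j)-r^{7/4}-r\big)-S(X)-r-\log4 .
$$
Since $S(X|B_j)\ge S(X|B_n)$, the two bounds imply $S(X|B_n)\le\frac12S(X)+Cr^{7/4}$.

Let $v(r)$ be the supremum of the entropies of $r\times r$ squares. The square $X_n$ has side $\kappa'r$ for a fixed odd integer $\kappa'$. Tile it by $r\times r$ squares and condition the central one on all the others. This gives $v(\kappa'r)\le(\kappa'^2-\frac12)v(r)+Cr^{7/4}$. Hence $v(r)\le Cr^{2-2\eta}$ along a geometric sequence, for some $\eta\in(0,1/8)$. A convex set of diameter $L$ is a union of $\mathcal O(L)$ such squares, of side comparable to $\sqrt L$, and $\mathcal O(L^{3/2})$ further sites. \done

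\section{Information across a thin collar}

\head{Collar Lemma.}
\emph{There is $\delta>0$ such that, for large $r$ and $m=r^{1-2\delta}$, convex sets satisfy}
$$
\Delta(X|X^m\setminus X)\le r^{1-\delta}\ \text{ if }\ \mathrm{diam}\,X\le10^3r,\qquad
S(X)\le r^{1-\delta}\ \text{ if }\ \mathrm{diam}\,X\le100m .
$$

The proof takes up this section. For large $L$ we use the parameters
$$
\varepsilon=\eta/20,\quad m=L^{1-\varepsilon},\quad s=s(L)+L,\quad M=\lceil L^\varepsilon\rceil,\quad K=4M^2,\quad\ell=m/K,\quad T=C_1sM^2,
$$
where $C_1$ is a sufficiently large constant. Let $X$ be convex with $\mathrm{diam}\,X+2m\le L$. The main step is the estimate
\begin{equation}\label{collar}
\Delta(X|X^m\setminus X)\le Cs/M .
\end{equation}

\head{A positive Hamiltonian.}
Following \cite{Kitaev,OA1}, set $k_x=|\overline{h_x}-\omega(h_x)|$, with $\beta=1/2$ in \eqref{filter}. Then $k_x\Omega=0$. For finitely supported $O$,
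$$
\sum_x\omega(O^\dagger k_xO)\ge\sum_x\omega(O^\dagger[\overline{h_x},O])=\omega(O^\dagger[H,O]),
$$
so the gap is retained. We have $\||A|-|B|\|\le\|A^2-B^2\|^{1/2}$ for self-adjoint $A,B$. Hence $k_x$ is within $Ce^{-c\sqrt r}$ of a positive operator supported in the ball of radius $r$ about $x$. In particular the sum above converges, since its terms equal $\omega(O^\dagger[k_x,O])$.

Let $\xi=\lceil\log^3L\rceil$. For $x\in X^{m+\xi}$, replace $k_x$ by its approximation of radius $\xi$, keeping its name. For all other $x$, use a radius just small enough to avoid $X^m$. The errors sum to $\err$. Compress the resulting sum to the finite-dimensional space of vectors $O\Omega$ with $O$ supported in $X^{m+2\xi}$, and divide by a constant. We obtain
$$
H'=\sum_{x\in X^{m+\xi}}k_x+H_{\rm ext},\qquad0\le k_x\le1,\quad H_{\rm ext}\ge0,
$$
where $H_{\rm ext}$ acts trivially on $X^m$. This Hamiltonian has lowest eigenvalue $\err$, a unique ground vector $\Omega'=\Omega+\err$, and a gap at least $c$. By \eqref{cont}, it suffices to prove \eqref{collar} for $\Omega'$.

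Divide the collar into bands $Y_j=X^{j\ell}\setminus X^{(j-1)\ell}$, $1\le j\le K$. Let $Y_0=X$, and let $Y_{K+1}$ be the remaining tensor factor. We use the same symbols for the Hilbert spaces.

\head{Brickwork Lemma.}
\emph{There are finite-dimensional spaces $\widetilde Y_j=Y_j\otimes E_j$, with $E_0$ and $E_{K+1}$ trivial, such that}
$$
e^{-TH'}=\mathcal A\,\mathcal C,\qquad\mathcal C=\bigotimes_{j\text{ odd}}C_j,\qquad\mathcal A=\bigotimes_{j\text{ even}}A_j,\qquad\|\mathcal A\|\,\|\mathcal C\|\le e^s .
$$
\emph{Here $0\le j\le K$, $C_j$ maps $Y_j\otimes Y_{j+1}$ to $\widetilde Y_j\otimes\widetilde Y_{j+1}$, and $A_j$ maps $\widetilde Y_j\otimes\widetilde Y_{j+1}$ to $Y_j\otimes Y_{j+1}$.}

\medskip
The time $T$ is much longer than the width $\ell$ of a band, but much shorter than $\ell^2$. The lemma expresses that imaginary-time evolution with positive terms spreads diffusively; compare \cite{GH}.

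\emph{Proof}: Let $y(x)$ be the distance from $x$ to the hull of $X$. Put $b=\xi^4$, and divide time into $n=\lfloor\ell/4b\rfloor$ steps of length $\tau=T/n$.

\emph{Complex couplings.} Choose independent heights $\theta_j$, uniformly in the middle third of each band. In step $i=0,\dots,n-1$, put $y_{j,i}=\theta_j-(-1)^jib$. For $x\in Y_j$ with $1\le j\le K$, multiply $k_x$ during this step by
$$
z_x=1-\exp\big(6\pi\sqrt{-1}\,(y_{j,i}-y(x))/\ell\big).
$$
All other terms keep the coefficient $z_x=1$. The time-ordered evolution is an entire function of the variables $\zeta_j=\exp(6\pi\sqrt{-1}\,\theta_j/\ell)$, which are uniform on the unit circle. Its average is thus its value at $\zeta=0$, namely $e^{-TH'}$.

Call $\{|y-y_{j,i}|<b/2\}$ the \emph{zone} of band $j$ in step $i$. It stays well inside the band. Successive zones are disjoint, and they move outwards for odd $j$ and inwards for even $j$. A term is \emph{slow} if its ball lies in a zone. Always $\mathrm{Re}\,z_x\ge0$, and slow terms have $|z_x|\le Cb/\ell$.

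\emph{Random gates.} Write $H_{\rm ext}$ as a sum of positive contractions, and treat these as further terms. Give each term a Poisson clock of rate $\mu_x$, and apply the gate $1-z_xk_x/\mu_x$ whenever the clock rings. For any rates, the expected product of the gates is the time-ordered evolution.

For terms that are not slow, take $\mu_x=1$. Their gates are contractions, because $|1-z_x|\le1$. For slow terms, take $\mu_x=\mu=c_1/(\xi^2\tau)$ with a small constant $c_1$. Their gates have norm at most $1+\iota$, where
$$
\iota=C(b/\ell\mu)^2\le(T/\ell^2)^2\log^CL\le1 .
$$
A zone has at most $CLb$ sites. So the expected number of slow gates in one band, over all steps, is at most $CL\ell$.

\emph{Cutting.} Fix a step and a zone. Every gate that is not slow in this zone is supported in one of the sets
$$
U_-=\{y\le y_{j,i}-b/2+2\xi\},\qquad U_+=\{y\ge y_{j,i}+b/2-2\xi\}.
$$
A \emph{crossing} is a chain of distinct slow gates of this step, with consecutive balls overlapping, that joins $U_-$ to $U_+$. Let $\nu$ be the largest number of crossings that share no gate. By Menger's theorem, some $\nu$ gates meet all crossings. Hence there is a bipartition of the sites, separating $U_-$ from $U_+$, that cuts at most these $\nu$ gates. Expand each of them in product unitaries across the bipartition. The sum of the absolute coefficients is at most $D=e^{C\xi^2}$ times the norm of the gate.

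For fermions, both factors of such a product may be odd. In that case insert between them the square of an auxiliary Majorana operator attached to the band, and give one copy to each side. Both factors are then even. The reorderings below only produce signs determined within single bands.

The total weight of this step and zone is at most $\mathbb E[(1+\iota)^{N}D^\nu]$, where $N$ counts its slow gates. This equals $e^{\iota\mathbb EN}\,\mathbb E'[D^\nu]$, where $\mathbb E'$ refers to the rate $(1+\iota)\mu\le2\mu$. A crossing contains at least $b/3\xi$ gates, and each ball overlaps at most $C\xi^2$ others. For small $c_1$, the expected number of crossings under $\mathbb E'$ is therefore
$$
\varpi\le CL^22^{-b/3\xi} .
$$
By the factorial moment formula for Poisson processes, the expected number of families of $l$ disjoint crossings is at most $\varpi^l/l!$. So $\mathbb E'[D^\nu]\le e^{D\varpi}$, and $D\varpi=\err$. The weights of all steps and bands multiply to at most
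\begin{equation}\label{weight}
\exp\big(KLT^2\ell^{-3}\log^CL+1\big)\le\exp\big(sL^{15\varepsilon-\eta}\log^CL+1\big)\le e^s ,
\end{equation}
where we used the Subvolume Lemma.

\emph{Assembling.} In each step, the $K$ bipartitions divide the system into territories $0,\dots,K$. After cutting, the operator of that step is a product over territories. Territory $j$ lies in $Y_j\cup Y_{j+1}$. Odd territories shrink from step to step. Their operators thus commute with all earlier operators of even territories, and can be applied first.

Let the label $v_j$ record $\theta_j$, the clocks of band $j$, and the terms chosen in its expansions. We have shown that
$$
e^{-TH'}=\int\prod_{j=1}^Kd\pi_j(v_j)\ \Big(\bigotimes_{j\text{ even}}O_j\Big)\Big(\bigotimes_{j\text{ odd}}O_j\Big).
$$
Here $O_j$ is a contraction on $Y_j\otimes Y_{j+1}$ that depends only on $v_j$ and $v_{j+1}$. The clocks outside the bands have been averaged within $O_0$ and $O_K$. The $\pi_j$ are positive measures, and the product of their masses is bounded by \eqref{weight}.

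By Carath\'eodory's theorem, applied to one measure at a time, we may assume that each $\pi_j$ has finite support. Take $E_j=L^2(\pi_j)$. Let $C_j$ send $\psi$ to the function $O_j(v_j,v_{j+1})\psi$, and let $A_j$ apply $O_j$ and integrate over its labels. Each of $\|\mathcal A\|^2$ and $\|\mathcal C\|^2$ is at most the product of the masses. For fermions, $E_j$ also contains the auxiliary mode, which $\mathcal C$ prepares in its vacuum and $\mathcal A$ projects back. \done

\head{Replicas.}
Fix a finite-dimensional space and take $k\to\infty$ copies. We write $\poly$ for factors that are polynomial in $k$. For a tensor factor $A$, the permutations of its copies decompose the space according to Young diagrams $\lambda$. Let $\widehat S_A=k^{-1}\log\dim[\lambda]$, where $[\lambda]$ is the irreducible representation of the symmetric group. We use three standard consequences of Schur-Weyl duality \cite{KW}.
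\begin{enumerate}
\item[(a)] The diagrams of nested or disjoint factors are commuting observables. They preserve the symmetric subspace, on which the diagrams of $A$ and $A^c$ agree. The diagram of $A$ is conserved by $(O_A\otimes O_{A^c})^{\otimes k}$, for any linear maps $O_A$ and $O_{A^c}$.
\item[(b)] There are $\poly$ many diagrams. In $A^{\otimes k}$, the eigenspace $\widehat S_A=x$ has dimension at most $\poly\cdot e^{kx}$. Every permutation-invariant density matrix on $A^{\otimes k}$ is at most $e^{-k\widehat S_A}$.
\item[(c)] In $\psi^{\otimes k}$, the probability that $\lambda/k$ deviates from the spectrum of $\psi_A$ by a fixed amount is exponentially small, uniformly in $\psi$. Also, $\widehat S_A$ differs from the Shannon entropy of $\lambda/k$ by $o(1)$.
\end{enumerate}

For a tripartition $(P,Y,F)$, put $\widehat I=\widehat S_P+\widehat S_{PY}-\widehat S_Y$. Let $\widehat I'$ belong to a second tripartition with $P'\subset P$ and $F'\subset F$. Then every symmetric vector satisfies
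\begin{equation}\label{recoupling}
\|e^{k\widehat I'/2}u\|\le\poly\,\|e^{k\widehat I/2}u\| .
\end{equation}
This is a recoupling bound in the spirit of \cite{CSW}. To prove it, we may assume that $u$ is a unit vector with definite diagrams on $P,Y,F$, and with $\widehat I=x$. By (a) and (b), its marginal on $PF$ is at most $\poly\cdot e^{kx}\sigma_P\otimes\sigma_F$, where the $\sigma$'s are normalized diagram projectors. By (b) again, its marginal on $P'F'$ is at most $\poly\cdot e^{k(x-\widehat S_{P'}-\widehat S_{F'})}$. The dimension bound for the eigenspaces of $\widehat S_{P'F'}$ now shows that $\widehat I'=x'$ has probability at most $\poly\cdot e^{k(x-x')}$. This proves \eqref{recoupling}.

\head{Proof of \eqref{collar}.}
In this proof, entropies and marginals refer to $\Omega'$. Let $q$ be the left side of \eqref{collar}, and write $P_t=Y_0\cdots Y_t$.

\emph{Tripartitions.} For $g=1,\dots,M$ and $0\le t<2M$, consider
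$$
P=P_{(4g-2)M-t},\qquad F=(P_{(4g-2)M+t})^c,\qquad J_g(t)=I(P:F).
$$
The function $J_g$ is decreasing and lies between $0$ and $2s$. So there is an even $t_g$ with
\begin{equation}\label{pigeon}
J_g(t_g)-J_g(t_g+1)\le2s/M .
\end{equation}
Call the tripartitions at $t_g$ \emph{inputs} and those at $t_g+1$ \emph{outputs}. The map $\mathcal C$ factorizes across every input, and $\mathcal A$ across every output.

Adjoin two copies $X',X''$ of $X$. We count $X''$ as part of every $P$, and $X'$ as part of every $F$. Let $I^{\rm in},I^{\rm out}$ and $\widehat I^{\rm in},\widehat I^{\rm out}$ denote the sums over $g$ of the mutual informations and of their replica versions. The observables for different $g$ commute by (a). We can therefore apply \eqref{recoupling} for one $g$ at a time, in the space between $\mathcal C$ and $\mathcal A$. For symmetric $u_0$, this gives
\begin{equation}\label{transfer}
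\|e^{k\widehat I^{\rm out}/2}u\|\le\poly\cdot e^{ks}\,\|e^{k\widehat I^{\rm in}/2}u_0\|,\qquad u=(e^{-TH'})^{\otimes k}u_0 .
\end{equation}

\emph{A trial state.} Let $\chi\in X'\otimes X''$ purify a copy of $\rho_X$ on $X'$. Let $\phi$ be obtained from $\Omega'\otimes\chi$ by swapping $X$ and $X'$. In $\phi$, the pair $XX''$ is pure. So for the $g$-th input, in terms of its physical regions,
\begin{equation}\label{trial}
I_\phi(P:F)=J_g(t_g)-S(X|P\setminus X)-S(X|PY\setminus X)\le J_g(t_g)+2S(X)-2q .
\end{equation}

Consider $X''$ and the physical regions $P\setminus X$, $PY\setminus X$, $Y$ of all inputs. Any two of them are nested or disjoint. Obtain $u_0$ from $\phi^{\otimes k}$ by restricting all their normalized diagrams to lie within $\epsilon$ of the corresponding spectra. Permuting the copies of $XX''$ leaves $u_0$ fixed. Hence $\widehat I^{\rm in}\le I^{\rm in}(\phi)+1$ on $u_0$, for small $\epsilon$ and large $k$. Moreover,
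$$
\langle(\Omega'\otimes\chi)^{\otimes k}|u_0\rangle=\langle\Omega'^{\otimes k}|\,\Pi\,\Pi_X\,\rho_X^{\otimes k}\,|\Omega'^{\otimes k}\rangle .
$$
Here $\Pi$ is the restriction on the physical regions, and $\Pi_X$ is the restriction on $X''$, moved to $X$. The three operators commute. With probability tending to one, the projectors equal $1$ and $\rho_X^{\otimes k}\ge e^{-k(S(X)+1/2)}$. Since the ground energy is $\err$, we conclude that $\|u\|\ge e^{-k(S(X)+1)}$.

\emph{Back to one copy.} Each of the following three events holds in $u$, up to a vector of norm at most $e^{-k(S(X)+2)}$:
\begin{itemize}
\item at most $k/M^2$ copies of the system are orthogonal to $\Omega'$, by the gap and the choice of $T$;
\item $\widehat I^{\rm out}\le I^{\rm in}(\phi)+5s$, by \eqref{transfer};
\item the normalized diagram of $X''$ is within $\epsilon$ of the spectrum of $\rho_X$, since $H'$ does not act on $X''$.
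\end{itemize}
The symmetric projector is $\poly$ times the average of $|\psi\rangle\langle\psi|^{\otimes k}$ over unit vectors. So some $\psi$ satisfies $|\langle\psi^{\otimes k}|u\rangle|\ge\|u\|/\poly$. Each event then has probability at least $1/\poly$ in $\psi^{\otimes k}$. Let $k\to\infty$ and then $\epsilon\to0$. By (c), binomial concentration and compactness, we obtain a unit vector $\psi$ such that
\begin{equation}\label{psi}
\langle\psi|\Omega'\rangle\langle\Omega'|\psi\rangle\ge1-M^{-2},\qquad I^{\rm out}(\psi)\le I^{\rm in}(\phi)+5s,\qquad\mathrm{spec}\,\psi_{X''}=\mathrm{spec}\,\rho_X .
\end{equation}

By Uhlmann's theorem, $\psi$ is within $C/M$ of a vector $\Theta=\Omega'\otimes\chi'$, where $\chi'$ purifies $\psi_{X''}$. For the $g$-th output, $I_\Theta(P:F)=J_g(t_g+1)+2S(X)$. By the Tail Lemma, $\Theta_P$ has weight $1-\err$ on a subspace of dimension at most $e^{4s}$. Apply to both states the channel on $P$ that keeps this subspace and replaces its complement by a flag. It can only lower $I_\psi$, and it changes $I_\Theta$ by $\err$. So \eqref{cont} gives
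$$
I_\psi(P:F)\ge J_g(t_g+1)+2S(X)-Cs/M .
$$
Sum over $g$ and use \eqref{pigeon}, \eqref{trial} and \eqref{psi}. The result is $2Mq\le Cs$. \done

\head{Proof of the Collar Lemma.}
Let $Z$ be convex with diameter at most $L$. Let $X$ consist of the sites whose disc of radius $m=L^{1-\varepsilon}$ lies in the hull of $Z$. The set $Z\setminus X$ meets at most $CL/m$ squares of a grid whose squares have diameter $m$. Let $B$ be the part of $Z$ in these squares. Then
$$
2S(Z)=I(Z:Z^c)\le I(Z\setminus B:Z^c)+2S(B)\le Cs/M+C(L/m)\,s(m),
$$
by \eqref{collar}. Take the supremum over $Z$ and absorb the first term. For large $L$, the function $f(L)=1+s(L)/L$ satisfies $f(L)\le Cf(L^{1-\varepsilon})$. Hence $s(L)\le L\log^CL$. Inserting this into \eqref{collar} proves the lemma with $\delta=\varepsilon/3$. \done

\section{Proof of the Cross Lemma}

The next lemma is a version of the amplification steps of \cite{OA1,OA2}, with a margin that varies in space.

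\head{Amplification Lemma.}
\emph{Let $A$ be finite, $F$ cofinite and $A\cap F=\emptyset$. Let $A'\subset A$, and let $F'\subset F$ be cofinite. Put $b(x)=\dist(x,A^c)$ on $A'$ and $b(x)=\dist(x,F^c)$ on $F'$. For each $\beta<1$, with constants depending also on $\beta$,}
$$
\|\rho_{A'F'}-\rho_{A'}\otimes\rho_{F'}\|_1\le Ce^{2I(A:F)}\,\epsilon,\qquad\epsilon=\sum_{x\in A'\cup F'}e^{-c\,b(x)^\beta}.
$$

\emph{Proof}: Write $I=I(A:F)$. The root fidelity of $\rho_{AF}$ and $\rho_A\otimes\rho_F$ is at least $e^{-I/2}$. By Uhlmann's theorem, there is an isometry $v$ from $(AF)^c$ to a space $B_1\otimes B_2$ such that $v\Omega$ has overlap at least $e^{-I/2}$ with a product vector across $AB_1|B_2F$. The marginal of $v\Omega$ on $AB_1$ thus has purity $z\ge e^{-2I}$.

Take the ordinary tensor product of two copies of the system. It has the gapped ground vector $\Psi=\Omega\otimes\Omega$. Let $\Sigma$ denote the swap of the two copies of a factor, and put
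$$
O=\Sigma_A\,(v\otimes v)^\dagger\,\Sigma_{B_1}\,(v\otimes v).
$$
This is a self-adjoint contraction with expectation $z$. Hence $\overline O\Psi=z\Psi$.

The algebras of $A'$ and $F'$ are generated by unitaries of bounded order that commute up to phases, boundedly many for each site. For spins these are the Weyl operators. For fermions they are the Majorana operators, multiplied by the total parity at the sites of $F'$. Now $O$ commutes with the algebra of $F$ and intertwines the two copies of the algebra of $A$. The dynamics is the same in both copies. By the Lieb-Robinson bound, a generator $u$ at $x$ therefore satisfies
$$
\|[\Sigma_{A'}\overline O,u]\|\le Ce^{-c\,b(x)^\beta}.
$$
Average $\Sigma_{A'}\overline O$ successively over conjugation by the powers of each generator, and take the self-adjoint part. This gives a self-adjoint $V$ that commutes with both copies of $A'F'$, and $\|\overline O-\Sigma_{A'}V\|\le C\epsilon$.

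It follows that $\Psi$ lies within $C\epsilon/z$ of the positive spectral subspace of $\Sigma_{A'}V$. The unitary $\Sigma_{A'}\,\mathrm{sgn}V$, with $\mathrm{sgn}\,0=1$, is the identity on that subspace. So it fixes $\Psi$ up to $C\epsilon/z$. On the first copy of $A'F'$, it turns the marginal $\rho_{A'F'}$ into $\rho_{A'}\otimes\rho_{F'}$. \done

\head{Wedges.}
Let $X$ be an $L\times L$ square, and let $F$ be the complement of its cross. We may assume that $L$ is large. Regard both sets as unions of closed unit cells centred at their sites. Then the corners of $X$ are not sites. Let $\varrho(x)$ be the distance from $x$ to the nearest corner. Considering $X$, $N(X)$ and $F$ in turn, one finds
\begin{equation}\label{geom}
\dist(x,X)+\dist(x,F)\ge\varrho(x)/2 .
\end{equation}
For $0\le\theta\le\theta_0=10^{-4}$, define the disjoint sets of sites
$$
X_{r,\theta}=\{\dist(x,X)\le\theta\varrho(x),\ \varrho(x)\ge r\},\qquad
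F_{r,\theta}=\{\dist(x,F)\le\theta\varrho(x),\ \varrho(x)\ge r\}.
$$
The first is finite and the second is cofinite. Put $a(r,\theta)=I(X_{r,\theta}:F_{r,\theta})$. We must bound $a(0,0)=\Delta(X|N(X))$.

\head{Restoring the tips.}
For large $r\le L/100$, we claim that
\begin{equation}\label{tips}
a(0,\theta)\le a(r,\theta)+Cr^{1-\delta}.
\end{equation}
Within distance $L/4$ of a corner, $X_{0,\theta}$ and $F_{0,\theta}$ are opposite wedges of opening less than $2\pi/3$. Let $u$ be the coordinate along the axis of a wedge, measured from its apex. Remove the tips $\{u<r\}$ of all eight wedges. The mutual information is then at most $a(r,\theta)$. With $m=r^{1-2\delta}$, restore each tip in the following order.
\begin{enumerate}
\item Add the part with $2m\le u\le r-2m$. It is convex, and its $m$-neighbourhood avoids both current sets.
\item Add the apex $\{u<2m\}$. Add also the two pieces of the strip $\{r-2m<u<r\}$ that lie within $2m$ of an edge of the wedge. These three sets are convex and have diameter at most $100m$.
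\item Add the rest of the strip. It is convex, and its buffer of width $m$ lies in the set being enlarged.
\end{enumerate}
Use the first bound of \eqref{ssa} in step 1, the third in step 2, and the second in step 3. By the Collar Lemma, each addition costs at most $2r^{1-\delta}$. This proves \eqref{tips}.

\head{Descent to a bounded scale.}
Put $r_i=2^{-i}L/100$ and $\theta_{i+1}=\theta_i-r_i^{-\delta/2}$. We continue as long as $r_i\ge r_*$, where $r_*$ is a large constant. It can be chosen so that all $\theta_i$ are nonnegative.

Initially $a(r_0,\theta_0)\le r_0^{1-\delta}$, by the Collar Lemma. Indeed, $X_{r_0,\theta_0}$ lies in the convex $\theta_0L$-neighbourhood of $X$. By \eqref{geom}, $F_{r_0,\theta_0}$ is at distance at least $L/300$ from $X$.

Suppose that $a(r_i,\theta_i)\le r_i^{1-\delta}$. Then $a(0,\theta_i)\le Cr_i^{1-\delta}$ by \eqref{tips}. Apply the Amplification Lemma to
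$$
A=X_{0,\theta_i},\quad F=F_{0,\theta_i},\quad A'=X_{r_{i+1},\theta_{i+1}},\quad F'=F_{r_{i+1},\theta_{i+1}} .
$$
The functions that define the wedges are $2$-Lipschitz, so $b(x)\ge r_i^{-\delta/2}\varrho(x)/2$. Fix $\beta<1$ with $(1-\delta/2)\beta>1-\delta$. The marginal on $A'F'$ is then within
$$
Cr_i^2\exp\big(Cr_i^{1-\delta}-c\,r_i^{(1-\delta/2)\beta}\big)\le r_i^{-4}
$$
of a product state.

The difference $a(r_{i+1},\theta_{i+1})-a(r_i,\theta_{i+1})$ is a sum of two conditional mutual informations. Each concerns the addition of at most $Cr_i^2$ sites, and each vanishes in a product state. By \eqref{cont}, and since $a$ increases with $\theta$,
$$
a(r_{i+1},\theta_{i+1})\le a(r_i,\theta_i)+C/r_i .
$$
For $i=0$, the whole of $A'$ has at most $Cr_0^2$ sites, so \eqref{cont} gives $a(r_1,\theta_1)\le C/r_0$ directly. Summing the geometric series, we get $a(r_{i+1},\theta_{i+1})\le C/r_*\le1$. This continues the induction.

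The descent ends with $r_i<r_*$ and $a(r_i,0)\le1$. Restoring the last $\mathcal O(r_*^2)$ sites costs at most $2\log d$ each. Hence $a(0,0)\le C$, which is the Cross Lemma. \done

\end{document}
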